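\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}

\title{Bulk universality from total positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the sine kernel limit of Christoffel--Darboux kernels is a consequence of total positivity, and needs neither polynomials nor a recurrence relation. For any smooth nondegenerate Markov system and any measure, the rescaled reproducing kernel converges to the sine kernel in measure, on the set where the measure has positive density and the diagonal of the kernel diverges. Pointwise convergence can fail everywhere, and we give a necessary and sufficient condition for it. We prove corresponding results for the nonsymmetric kernels of polynomial ensembles. These give bulk universality in measure for every AT system of multiple orthogonal polynomials, and for the external source, two-matrix and Muttalib--Borodin models with general potentials.
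\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a locally finite positive Borel measure on an open interval $I\subset\R$, and let $g_0,g_1,\dots$ be real continuous functions on $I$ which are linearly independent elements of $L^2(\mu)$. Orthonormalizing them gives functions $\varphi_j$, and
\[
K_n(x,y)=\sum_{j=0}^{n-1}\varphi_j(x)\varphi_j(y)
\]
reproduces the space $\cG_n=\operatorname{span}\{g_0,\dots,g_{n-1}\}$. It is also the correlation kernel of the ensemble
\begin{equation}\label{ensemble}
\frac1{Z_n}\Bigl(\det[g_{i-1}(x_j)]_{i,j=1}^n\Bigr)^2\prod_{j=1}^n d\mu(x_j),
\end{equation}
whose mean density is $d\Lambda_n(x)=K_n(x,x)\,d\mu(x)$. We write
\begin{equation}\label{density}
f_\mu(\xi)=\lim_{\e\downarrow0}\frac{\mu((\xi-\e,\xi))}\e=\lim_{\e\downarrow0}\frac{\mu([\xi,\xi+\e))}\e
\end{equation}
when these limits exist and agree. Bulk universality at $\xi$ means that, with $\tau_n=\tau_n(\xi)=f_\mu(\xi)K_n(\xi,\xi)$,
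\begin{equation}\label{bulk}
\lim_{n\to\infty}\frac{K_n(\xi+x/\tau_n,\xi+y/\tau_n)}{K_n(\xi,\xi)}=\frac{\sin\pi(x-y)}{\pi(x-y)}
\end{equation}
locally uniformly in $(x,y)\in\R^2$.

For $g_j=x^j$ this is well understood. Lubinsky proved \eqref{bulk} for a class of regular measures \cite{Lub09} and, in the sense of convergence in measure, for all compactly supported measures \cite{Lub12}. Eichinger--Luki\'c--Simanek \cite{ELS} proved it for determinate moment problems at every point with $0<f_\mu(\xi)<\infty$. (They state the condition through the Weyl $m$-function; the two forms are equivalent by \cite{Loomis}.) Converse statements and other limit kernels were obtained in \cite{ELW,EKLY}. The papers \cite{ELS,ELW,EKLY} rest on canonical systems and de Branges spaces, so they need $2\times2$ transfer matrices. For other systems of functions, universality has been proved one family at a time; see \cite{DL} for rational functions.

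This leaves open which property of polynomials is responsible for the sine kernel. We show that it is the bound on the number of their zeros.

\begin{hypothesis}\label{hypMarkov}
The functions $g_j$ form a Markov system: $g_0>0$, and for each $k$ the determinant $\det[g_{i-1}(x_j)]_{i,j=1}^k$ does not change sign on $\{x_1<\dots<x_k\}\subset I^k$.
\end{hypothesis}

The determinants are allowed to vanish. We call $\xi\in I$ a \emph{regular point} if $0<f_\mu(\xi)<\infty$ and if, for each $k$, the functions $g_0/g_0,\dots,g_k/g_0$ are $C^\infty$ near $\xi$ and have nonzero Wronskian at $\xi$. No uniformity in $k$ is required.

\begin{theorem}\label{thmMeasure}
Assume Hypothesis~\ref{hypMarkov}. Let $E$ be a bounded measurable set of regular points such that $K_n(\xi,\xi)\to\infty$ for $\xi\in E$. Then for every $r>0$,
\[
\sup_{|x|,|y|\le r}\left|\frac{K_n(\xi+x/\tau_n,\xi+y/\tau_n)}{K_n(\xi,\xi)}-\frac{\sin\pi(x-y)}{\pi(x-y)}\right|\longrightarrow0
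\]
in Lebesgue measure on $E$.
\end{theorem}

At a single point, the only obstruction is a shortage of particles on one side.

\begin{theorem}\label{thmPoint}
Assume Hypothesis~\ref{hypMarkov}, and let $\xi$ be a regular point with $K_n(\xi,\xi)\to\infty$. Then \eqref{bulk} holds if and only if there is $\gamma\in(0,1)$ such that, for arbitrarily large $R$,
\begin{equation}\label{novoid1}
\liminf_{n\to\infty}\ \min_\pm\Lambda_n\bigl(\xi\pm\tau_n^{-1}[\gamma R,R]\bigr)\ge\gamma R.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item If the $g_j$ are real analytic, all but countably many points with $0<f_\mu<\infty$ are regular. If they are complete in $L^2(\mu)$, then $K_n(\xi,\xi)\to\infty$ at almost all such points, since $\Lambda_n(A)\to\dim L^2(A,\mu)$ for every Borel set $A$.
\item The theorems apply, with any measure, to M\"untz systems $x^{\lambda_j}$ with arbitrary real exponents, to rational functions with arbitrary poles in $\R\setminus I$, and to Gaussians $e^{-(x-t_j)^2}$ with arbitrary centers.
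\item Convergence in measure cannot be improved to convergence almost everywhere: in Example~\ref{exAiry}, \eqref{bulk} fails at every point. For polynomials, \cite{ELS} shows that this does not happen, and we do not reprove that result.
\item Lubinsky's second approach \cite{Lub08} deduces \eqref{bulk}, for polynomials, from the exact limit on the diagonal. Condition \eqref{novoid1} asks only for a lower bound of the right order. It holds, for instance, if $K_n(x,x)\ge\delta K_n(\xi,\xi)$ in a neighborhood of $\xi$.
\end{enumerate}
\end{remark}

In many random matrix models the kernel is not symmetric. The eigenvalues form a \emph{polynomial ensemble} \cite{Bor,KSt},
\[
\frac1{Z_n}\prod_{i<j}(x_j-x_i)\,\det[g_{i-1}(x_j)]_{i,j=1}^n\prod_{j=1}^n d\mu(x_j),
\]
where the Markov system $g_0,\dots,g_{n-1}$ may depend on $n$. In this setting we always assume that $x^ig_j\in L^1(\mu)$ for $i,j<n$ and that the $g_j$ are linearly independent in $L^1(\mu)$. By Andr\'eief's identity, there is a unique kernel $\cK_n(z,y)$ which is a polynomial of degree less than $n$ in $z$ and obeys
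\[
\int\cK_n(x,y)g(x)\,d\mu(x)=g(y),\qquad g\in\cG_n.
\]
It is the correlation kernel of the ensemble, and $\cK_n(x,x)\ge0$. We define $\Lambda_n$ and $\tau_n$ as before, with $\cK_n$ in place of $K_n$.

\begin{theorem}\label{thmModels}
Let $E$ be a bounded measurable set on which $0<f_\mu<\infty$, and let $V$ be continuous and differentiable almost everywhere on $I$. Let $\cG_n$ be spanned by one of the following families.
\begin{enumerate}[(a)]
\item The first $n$ functions of a fixed Markov system for which the points of $E$ are regular.
\item The functions $x^iw_l(x)$, $0\le i<n_l$, $1\le l\le d$, for any multi-index with $n_1+\dots+n_d=n$. Here $w_1,\dots,w_d$ is a fixed AT system: the $w_l$ are positive and continuous, and these functions form a Chebyshev system for every multi-index.
\item The functions $e^{-nV(x)}\psi(x)^j$, $j<n$, where $\psi$ is $C^\infty$ and $\psi'>0$.
\item The functions $e^{-nV(x)+na_{n,j}x}$, $j<n$, with real $a_{n,j}$ and $\sup|a_{n,j}|<\infty$. Repeated exponents are accompanied by powers of $x$.
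\item The functions $e^{-nV(x)}\int_\R t^je^{n(xt-W(t))}dt$, $j<n$, where $W$ is continuous and $W(t)/|t|\to\infty$ as $|t|\to\infty$.
\end{enumerate}
Then for all $\delta,\e,r>0$, the Lebesgue measure of the set of $\xi\in E$ for which $\tau_n(\xi)\ge\delta n$ and
\begin{equation}\label{badset}
\inf_{c\in\R}\ \sup_{|x|,|y|\le r}\left|e^{-c(x-y)}\frac{\cK_n(\xi+x/\tau_n,\xi+y/\tau_n)}{\cK_n(\xi,\xi)}-\frac{\sin\pi(x-y)}{\pi(x-y)}\right|>\e
\end{equation}
tends to $0$.
\end{theorem}

The condition $\tau_n(\xi)\ge\delta n$ says that $\xi$ is in the bulk, and the factor $e^{-c(x-y)}$ cancels from all correlation functions. No limiting density is assumed to exist.

Case (b) is that of multiple orthogonal polynomials \cite{Kui}. For Lebesgue measure, (c) contains the unitary and Muttalib--Borodin ensembles, (d) is the Hermitian model with an arbitrary bounded external source, and (e) describes one matrix of the two-matrix model. Unitary ensembles are treated in \cite{LL} under smoothness assumptions. For the other models, the sine kernel has been derived from contour integrals or Riemann--Hilbert asymptotics for particular analytic data; see, e.g., \cite{BK,DK,Zhang,CW}. Those results are pointwise, and so are more precise where they apply. The general results known to us for multiple orthogonal polynomials concern macroscopic statistics \cite{Hardy,SVA}.

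All of the above follows from two statements about sequences of systems, written in microscopic coordinates.

\begin{hypothesis}\label{hypFlat}
For infinitely many $n$ we are given a measure $\mu_n$ and a Markov system $g_{n,0},\dots,g_{n,n-1}$ on an interval $I_n$. Every compact set lies in $I_n$ for large $n$, and $\mu_n\to dx$ vaguely. After a triangular change of basis, for some $a\in\R$ and every fixed $j$,
\begin{equation}\label{flat}
g_{n,0}\to e^{ax}\ \text{ locally uniformly},\qquad g_{n,j}/g_{n,0}\to x^j/j!\ \text{ in }C^\infty_{\mathrm{loc}}(\R).
\end{equation}
\end{hypothesis}

Nothing beyond the Markov property is assumed about $g_{n,j}$ for $j$ growing with $n$. For example, spaces of splines with arbitrary knots satisfy \eqref{flat} if the degree tends to infinity.

\begin{theorem}\label{thmSym}
Assume Hypothesis~\ref{hypFlat} with $a=0$, and let $K_n(0,0)\to1$. Suppose that for some $\gamma\in(0,1)$ and arbitrarily large $R$,
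\begin{equation}\label{novoid}
\liminf_{n\to\infty}\ \min_\pm\Lambda_n(\pm[\gamma R,R])\ge\gamma R.
\end{equation}
Then $K_n(x,y)\to\dfrac{\sin\pi(x-y)}{\pi(x-y)}$ locally uniformly on $\R^2$.
\end{theorem}

\begin{theorem}\label{thmPoly}
Assume Hypothesis~\ref{hypFlat}. Let $\Lambda_n$ be the mean density of the polynomial ensemble, and let $m_n(z)=\int(x-z)^{-1}d\Lambda_n(x)$ on the upper half-plane $\C_+$. The following are equivalent.
\begin{enumerate}[(i)]
\item There is a compact set $\cC\subset\C_+$ such that, for each sufficiently large $t$, we have $m_n(it)\in\cC$ for all large $n$.
\item There are points $\zeta_n=-c_n+i\pi\rho_n$ in a compact subset of $\C_+$ such that, locally uniformly in $(z,y)\in\C\times\R$,
\[
\cK_n(z,y)-e^{c_n(z-y)}\frac{\sin\pi\rho_n(z-y)}{\pi(z-y)}\longrightarrow0.
\]
\end{enumerate}
In this case $\limsup_n|m_n(it)-\zeta_n|\le C/t$ for all $t>0$, with an absolute constant $C$.
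\end{theorem}

We do not treat biorthogonal ensembles formed from two different non-polynomial systems.

We now describe the proofs. The measure $K_n(\cdot,y)\mu-\delta_y$ annihilates $\cG_n$ and has almost the least number of sign changes compatible with this. Hence Rolle's inequality is an equality for all its iterated primitives. This use of the Budan--Fourier count follows de Boor--Schoenberg \cite{dBS} and is set up in Section~\ref{secSigns}.

In Section~\ref{secSym} we prove that the product of the $k$-th derivative of the kernel and the $(k+1)$-st primitive of this measure is at most $K_n(y,y)$, for every $k$. Derivatives detect the highest frequency and primitives the lowest, so the limit is a sharp frequency cutoff. The principle is akin to the theorems of P\'olya--Wiener \cite{PW} and Roe \cite{Roe}.

Polynomial ensembles admit no such $L^2$ argument. We prove instead a rigidity theorem for Laguerre--P\'olya functions in Section~\ref{secLP}. It is a counterpart, for integration, of the fact that repeated differentiation evens out zeros \cite{FR,COR}. The complex Burgers equation which appears there is familiar in that context, cf.\ \cite{Ste}, and the rescaling of Herglotz functions is modeled on \cite{ELS}. Theorem~\ref{thmPoly} is proved in Section~\ref{secPoly}, and the remaining theorems in Section~\ref{secMeasure}.

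\section{Markov systems and sign changes}\label{secSigns}

\subsection{Reduction to extended systems}
In Theorems~\ref{thmSym} and~\ref{thmPoly} we may assume the following, provided that $\cK_n(z,y)$ is replaced by $e^{ay}\cK_n(z,y)$ in Theorem~\ref{thmPoly}(ii).
\begin{enumerate}[(R1)]
\item We have $g_{n,0}=1$, the $g_{n,j}$ are real analytic on $\R$, and $g_{n,j}\to x^j/j!$ in $C^\infty_{\mathrm{loc}}$. A nonzero element of $\cG_k$ has at most $k-1$ real zeros, counted with multiplicity.
\item The measure $\mu_n$ lives on a compact interval $J_n$, has a positive continuous density there, and tends vaguely to $e^{ax}dx$.
\end{enumerate}
To see this, divide the system by $g_{n,0}$, and multiply the measure by $g_{n,0}^2$ in Theorem~\ref{thmSym} or by $g_{n,0}$ in Theorem~\ref{thmPoly}. Restrict the measure to a large compact interval and approximate it weakly by one as in (R2). Restrict the functions to a slightly larger interval, convolve them with a narrow Gaussian, and divide once more by the first function. The Gaussian kernel is extended totally positive, so the composition formula gives the bound on zeros in (R1); see \cite{KS}.

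For fixed $n$, the approximations can be made so fine that the Gram matrix changes as little as we wish. The same then holds for the kernel and $m_n$ on compact sets, and for $\Lambda_n$ in the weak topology. A diagonal choice preserves the hypotheses and conclusions, with a smaller $\gamma$ in \eqref{novoid}.

We assume (R1) and (R2) through Section~\ref{secPoly}, and often omit the index $n$.

\subsection{Derivatives and primitives}
We recall P\'olya's factorization \cite{KS}. Put
\[
L_0f=f,\qquad \sigma_k=(L_{k-1}g_k)',\qquad L_kf=(L_{k-1}f)'/\sigma_k,\qquad 1\le k<n.
\]
The $\sigma_k$ are ratios of Wronskians and do not vanish, so we may take them positive. By (R1), $\sigma_k\to1$ in $C^\infty_{\mathrm{loc}}$ as $n\to\infty$. The kernel of $L_k$ is $\cG_k$. By Rolle's theorem, a nonzero element of $L_k\cG_n$ has at most $n-k-1$ zeros. Let $\Gamma_0=1$ and
\[
\Gamma_k(t,x)=\int_x^t\sigma_1(t_1)\int_x^{t_1}\sigma_2(t_2)\cdots\int_x^{t_{k-1}}\sigma_k(t_k)\,dt_k\cdots dt_1 .
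\]
Then $\Gamma_k(\cdot,x)\in\cG_{k+1}$ and $\partial_x\Gamma_k=-\sigma_k(x)\Gamma_{k-1}$.

For a real measure or function $\nu$ on $J$, let $S(\nu)$ be its number of sign changes, and $S(\nu;x_1,x_2)$ that number on $(x_1,x_2)$. If $\nu\ne0$ and $S(\nu)=m$, then $\nu$ is a sum of $m+1$ \emph{pieces} of alternating signs, carried by consecutive intervals (which may be points). Integrating the determinant of the system shows that any $k$ pieces are linearly independent as functionals on $\cG_k$. In particular,
\begin{equation}\label{basic}
\nu\ne0,\quad\nu\perp\cG_k\quad\Longrightarrow\quad S(\nu)\ge k.
\end{equation}

For $\nu\perp\cG_n$ define
\[
U_0=\nu,\qquad U_1(x)=\nu((-\infty,x]),\qquad U_{k+1}(x)=\int_{-\infty}^x\sigma_kU_k\,dt.
\]
Differentiation in $x$ shows that, for $0\le k<n$,
\begin{equation}\label{Uformula}
U_{k+1}(x)=(-1)^k\int_{t\le x}\Gamma_k(t,x)\,d\nu(t)=(-1)^{k+1}\int_{t>x}\Gamma_k(t,x)\,d\nu(t).
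\end{equation}
Thus $U_1,\dots,U_n$ vanish outside $J$.

Suppose now that $\nu=\phi\mu-\beta\delta_y$, where $\phi\not\equiv0$ is real analytic, $\beta\in\R$, and $y$ is interior to $J$. By the sign of $U_0(x)$ we mean that of $\phi(x)$. We call an interior point $x\ne y$ \emph{generic} if no $U_k$ vanishes there; this excludes finitely many points. At a generic point let $e_k(x)=1$ if $U_k(x)$ and $U_{k+1}(x)$ have opposite signs, and $e_k(x)=0$ otherwise.

\begin{lemma}\label{lemRolle}
Let $\nu\perp\cG_n$ be of this form, with $S(\nu)\le n+1$. For generic $x_1<x_2$ and $0\le k<n$,
\begin{equation}\label{Rolle}
S(U_k;x_1,x_2)-S(U_{k+1};x_1,x_2)=e_k(x_2)-e_k(x_1).
\end{equation}
In particular, $S(U_k;x_1,x_2)\ge S(\nu;x_1,x_2)-k$.
\end{lemma}

\begin{proof}
Let $d_k(x_1,x_2)$ be the left side minus the right side. It is even and additive over adjacent intervals.

It is also nonnegative. This is clear if $m=S(U_{k+1};x_1,x_2)$ is zero. Otherwise choose $x_1=t_0<\dots<t_m=x_2$ at which $U_{k+1}$ alternates in sign. Somewhere in $(t_{i-1},t_i)$, $U_k$ has the sign of $U_{k+1}(t_i)$. Including the signs at $x_1$ and $x_2$, we find $(m-1)+(1-e_k(x_1))+e_k(x_2)$ sign changes of $U_k$.

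Near the left endpoint of $J$ all $e_k$ equal $0$, and near the right endpoint they equal $1$. For $x_1,x_2$ near these endpoints, $\sum_kd_k=S(\nu)-S(U_n)-n\le1$. Hence all $d_k$ vanish, on every interval.
\end{proof}

\subsection{Localization}
Orthogonality to $\cG_k$ can be localized at no cost in total variation.

\begin{lemma}\label{lemPartition}
Let $0\ne\nu\perp\cG_n$, $S(\nu)\le n+1$ and $1\le k\le n$. Suppose that each of the intervals $\pm[A,R]$, where $0<A<R$, contains at least $k$ pieces of $\nu$. Then there is a function $0\le\theta\le1$, equal to $1$ on $(-A,A)$ and to $0$ off $[-R,R]$, such that $\theta\nu\perp\cG_k$.
\end{lemma}

\begin{proof}
Up to a factor, there is exactly one combination of $l+1$ given consecutive pieces which annihilates $\cG_l$. By \eqref{basic} its coefficients can be taken positive. Call such a combination an $l$-block.

A positive combination of $l+2$ consecutive pieces which annihilates $\cG_l$ is a linear combination of two $l$-blocks. Both coefficients are positive, as the first and last pieces show. Since $\nu$ has $n+1$ or $n+2$ pieces, downward induction on $l$ writes $\nu$ as a sum of $k$-blocks. Let $\theta\nu$ be the sum of those blocks which involve a piece meeting $(-A,A)$.
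\end{proof}

\section{Universality from lower bounds on the density}\label{secSym}

In this section we prove Theorem~\ref{thmSym}. Let
\[
\kappa_n=K_n(\cdot,0),\qquad \nu_n=\kappa_n\mu_n-\delta_0 .
\]
Then $\nu_n\perp\cG_n$ and $S(\nu_n)\le n+1$. We denote its primitives by $U_{n,k}$.

\begin{lemma}\label{lemProduct}
For $1\le k\le n-2$ and $x$ interior to $J_n$,
\[
|L_k\kappa_n(x)\,U_{n,k+1}(x)|\le K_n(0,0).
\]
\end{lemma}

\begin{proof}
Let $T(t)=\Gamma_k(t,x)1_{t>x}$. For $s\ge0$, let $f_s$ be the orthogonal projection of $T$ onto $\cG_n$ in $L^2(\mu+s\delta_0)$. We claim that
\begin{equation}\label{zeroone}
0\le L_kf_s(x)\le1.
\end{equation}
By \eqref{basic}, $f_s-T$ has at least $n$ sign changes, so $v=L_kf_s-1_{t>x}$ has at least $n-k$. If \eqref{zeroone} fails, the two one-sided limits of $v$ at $x$ have the same strict sign. Then $v$ has at least $n-k$ zeros and keeps its sign between consecutive ones. Its derivative has opposite signs near the two ends of each such interval, so the continuous function $L_{k+1}f_s$ changes sign there. This gives $n-k-1$ sign changes, which is too many for an element of $L_{k+1}\cG_n$. The claim follows.

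The orthogonality relations give
\[
f_s=f_0+\frac{s\,(T-f_0)(0)}{1+sK_n(0,0)}\,\kappa_n .
\]
By \eqref{Uformula}, $(f_0-T)(0)=\int T\,d\nu_n=\pm U_{n,k+1}(x)$. Now use $|L_kf_s(x)-L_kf_0(x)|\le1$ and let $s\to\infty$.
\end{proof}

In the next three lemmas we assume \eqref{novoid} and $K_n(0,0)\to r\in(0,\infty)$. Since $\int\kappa_n^2d\mu_n=K_n(0,0)$, we can pass to a subsequence along which, vaguely,
\[
\nu_n\to\nu=\kappa\,dx-\delta_0,\qquad\kappa\in L^2(\R).
\]
With $\hat f(\omega)=\int e^{-i\omega x}f(x)\,dx$ we have $\hat\nu=\hat\kappa-1$.

\begin{lemma}\label{lemGap}
The function $\hat\nu$ vanishes almost everywhere on $(-b,b)$, where $b=\gamma/50$.
\end{lemma}

\begin{proof}
We use the fact, going back to Jacobi, that least squares approximation is an average of interpolations. Let $x_1,\dots,x_n$ have the law \eqref{ensemble}, and let $\ell_j\in\cG_n$ obey $\ell_j(x_i)=\delta_{ij}$. Cramer's rule and Andr\'eief's identity give
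\begin{equation}\label{Jacobi}
\E\sum_j\ell_j(0)\delta_{x_j}=\kappa_n\mu_n,\qquad
\E\sum_j\ell_j(0)^2\delta_{x_j}=K_n(0,0)\mu_n .
\end{equation}

Fix a large $R$ as in \eqref{novoid}. Mark each $x_j$ independently with probability $p(x_j)$, where $p$ is constant on each of the intervals $\pm[\gamma R,R]$ and zero elsewhere. For large $n$ we can choose $p\le1/2$ so that each interval contains on average $\gamma R/4$ marked points. Let $Y$ be the set of marked points.

The number of marked points in an interval is a sum of independent Bernoulli variables \cite{HKPV}. Hence $\E|Y|^2\le CR^2$. By Chernoff's bound, outside an event $B$ of probability at most $2e^{-\gamma R/32}+2^{-n}$, we have $|Y|<n$ and both intervals contain more than $k=\lfloor\gamma R/8\rfloor$ marked points.

Put $\nu_Y=\E[\sum_j\ell_j(0)\delta_{x_j}\mid Y]-\delta_0$. Then $\nu_Y\perp\cG_n$ and $\E\nu_Y=\nu_n$. Given $Y$, the unmarked points form the ensemble \eqref{ensemble} of the space $\{g\in\cG_n:g|_Y=0\}$ and the measure $(1-p)\mu_n$. If $h$ is the reproducing kernel of that space at $0$, then \eqref{Jacobi} gives
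\[
\nu_Y=h(1-p)\mu_n+\sum_{y\in Y}c_y\delta_y-\delta_0 .
\]
The extremal property of reproducing kernels and Jensen's inequality give, respectively,
\[
\int h^2(1-p)\,d\mu_n=h(0)\le2K_n(0,0),\qquad
\E\sum_{y\in Y}c_y^2\le K_n(0,0)\int p\,d\mu_n\le CR.
\]
Let $M=|\nu_Y|([-2R,2R])$. Since $\sum|c_y|\le|Y|^{1/2}(\sum c_y^2)^{1/2}$, H\"older's inequality yields $(\E M^{4/3})^{3/4}\le CR$ for large $n$, with $C$ independent of $R$.

Off $B$, $h$ is nonzero and has at most $n-1$ zeros. A zero of multiplicity $q$ accounts for at most $q$ sign changes of $\nu_Y$, whether or not it carries an atom, and the origin accounts for two. Thus $S(\nu_Y)\le n+1$. If some $y\in Y$ accounted for no sign change, its multiplicity would be at least two and we would get $S(\nu_Y)<n$. So $\nu_Y$ changes sign at every point of $Y$, and Lemma~\ref{lemPartition} applies with $A=\gamma R$.

Let $\hat\phi\in C_c^\infty(-b,b)$. On $[-R,R]$, $\phi$ differs from its Taylor polynomial of degree $k-1$ by at most $C_\phi(bR)^k/k!\le C_\phi2^{-k}$. This polynomial is a uniform limit of elements of $\cG_k$ as $n\to\infty$. Let $0\le\chi\le1$ be continuous, equal to $1$ on $[-R,R]$ and supported in $[-2R,2R]$. Off $B$, split $\chi=\theta+(\chi-\theta)$; on $B$, use H\"older's inequality. This gives
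\[
\left|\int\phi\chi\,d\nu\right|=\lim_{n\to\infty}\left|\E\int\phi\chi\,d\nu_Y\right|
\le C_\phi R\Bigl(2^{-k}+\sup_{|x|\ge\gamma R}|\phi(x)|+e^{-\gamma R/128}\Bigr).
\]
Letting $R\to\infty$ we get $\int\phi\,d\nu=0$.
\end{proof}

We can therefore define primitives $V_k$ of $\nu$ by $\hat V_k=(i\omega)^{-k}\hat\nu$, with $V_1$ right continuous. We have $\hat V_1\in L^2$ and $\hat V_2\in L^1$. All $V_k$ tend to $0$ at $\pm\infty$, and $|V_k|\le Cb^{-k}$ for $k\ge2$.

\begin{lemma}\label{lemPrimitives}
For each $k\ge1$, $U_{n,k}\to V_k$ locally uniformly.
\end{lemma}

\begin{proof}
Suppose that $\kappa$ has constant sign on $(A,\infty)$, where $A>0$. Repeated integration from $+\infty$ gives
\[
\int_A^\infty\frac{(x-A)^k}{k!}|\kappa(x)|\,dx=|V_{k+1}(A)|\le Cb^{-k},
\]
so $\kappa$ has an exponential moment on that half-line. If this happened on both sides, $\hat\nu$ would be real analytic. By Lemma~\ref{lemGap} it would vanish, which is impossible.

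Hence $\kappa$ changes sign infinitely often outside any interval $[-A,A]$. So there is a compact interval outside $[-A,A]$ on which $\nu_n$ has more than $k$ sign changes for all large $n$. By Lemma~\ref{lemRolle}, $U_{n,k}$ has a zero there.

There are constants $c_n$ with $U_{n,k}-V_k-c_n\to0$ locally uniformly. For $k=1$ this follows from vague convergence and the Cauchy--Schwarz inequality, and for $k>1$ from the statement for $k-1$. Evaluating at the zero just found gives $\limsup|c_n|\le\sup_{|x|\ge A}|V_k(x)|$. Let $A\to\infty$.
\end{proof}

\begin{lemma}\label{lemSinc}
We have $\kappa_n(x)\to\sin(\pi rx)/(\pi x)$ locally uniformly.
\end{lemma}

\begin{proof}
Fix $x_0\in\R$. For $m\ge2$, the numbers $V_{m+j}(x_0)$, $j\ge0$, are nonzero multiples of the moments of a compactly supported measure, namely the image of $e^{i\omega x_0}\hat V_m(\omega)\,d\omega$ under $\omega\mapsto1/\omega$. This measure is not zero. So $V_{k+1}(x_0)\ne0$ for infinitely many $k$.

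For such $k$, Lemmas~\ref{lemProduct} and~\ref{lemPrimitives} show that $L_k\kappa_n$ is bounded near $x_0$. There, $\kappa_n$ is the sum of a function bounded in $C^k$ and an element of $\cG_k$. The coefficients of the latter are bounded, because $\kappa_n$ is bounded in $L^2(\mu_n)$ and the local Gram matrix of $g_{n,0},\dots,g_{n,k-1}$ has a positive definite limit. It follows that $\kappa_n\to\kappa$ in $C^\infty_{\mathrm{loc}}$. Thus $\kappa(0)=r$ and
\[
|\kappa^{(k)}(x)V_{k+1}(x)|\le r\qquad\text{for all }x\in\R,\ k\ge1 .
\]

Let $\hat\psi\in C_c^\infty(\R)$. Since $\psi V_{k+1}$ lies in the Sobolev space $H^k$, Parseval's formula gives
\[
\int\psi\,\kappa^{(k)}V_{k+1}\,dx=\frac1{4\pi^2}\iint\Bigl(\frac\omega\eta\Bigr)^k\hat\kappa(\omega)\hat V_1(\eta)\hat\psi(-\omega-\eta)\,d\omega\,d\eta .
\]
Without the factor $(\omega/\eta)^k$ the integrand is integrable, by Young's inequality. On its support $|\eta|\ge b$ and $\omega+\eta$ is bounded, so $\omega/\eta$ is bounded. The right side is therefore the $k$-th moment of a compactly supported complex measure on $\R$.

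These moments are bounded by $r\|\psi\|_1$. So the Cauchy transform of the measure extends analytically to $|z|>1$, and the measure is carried by $[-1,1]$. Now $\psi$ is arbitrary, and $(\omega/\eta,\omega+\eta)$ are coordinates on $\{|\omega|>|\eta|>0\}$. We conclude that
\[
\hat\kappa(\omega)\,\bigl(\hat\kappa(\eta)-1\bigr)=0\qquad\text{for almost all }(\omega,\eta)\text{ with }|\omega|>|\eta|.
\]
Let $(-\omega_0,\omega_0)$ be the largest symmetric interval on which $\hat\kappa=1$ almost everywhere. Then $\hat\kappa$ vanishes outside it, so $\kappa(x)=\sin(\omega_0x)/(\pi x)$. Finally, $\kappa(0)=r$ gives $\omega_0=\pi r$. The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSym}]
Hypothesis~\ref{hypFlat} and \eqref{novoid} survive bounded translations, with a smaller $\gamma$. So if $y_n\to y$ and $K_n(y_n,y_n)\to r\in(0,\infty)$ along a subsequence, then along it
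\begin{equation}\label{shifted}
K_n(x,y_n)\to\frac{\sin\pi r(x-y)}{\pi(x-y)}\qquad\text{locally uniformly in }x.
\end{equation}
It remains to prove that $K_n(y,y)\to1$ locally uniformly.

Suppose that $K_n(y_0,y_0)\to1$, but that $K_n(y,y)$ does not tend to $1$ uniformly on $|y-y_0|\le1/4$. By continuity, along a subsequence there are points $y_n\to y$ in this interval with $K_n(y_n,y_n)=r$, for some $r\in(0,2)$, $r\ne1$. Put $d=y-y_0$. Symmetry of the kernel and \eqref{shifted} give $\sin(\pi rd)/(\pi d)=\sin(\pi d)/(\pi d)$. This is impossible, since for $|d|\le1/4$ the left side is strictly increasing in $r\in(0,2)$. Starting from $y_0=0$ and iterating, we cover any compact set.
\end{proof}

\section{Rigidity in the Laguerre--P\'olya class}\label{secLP}

Let $\LP$ be the set of real entire functions $f$ without nonreal zeros such that $H_f=-f'/f$ has nonnegative imaginary part on $\C_+$. For such $f$, $|f(x+iy)|$ is nondecreasing in $y\ge0$. We call $f\in\LP$ \emph{balanced} if $H_f(iy)$ stays in a compact subset of $\C_+$ as $y\to\infty$.

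The zeros of a balanced function are unbounded in both directions. Indeed, the Herglotz representation of $H_f$ has no linear term, so, summing over the zeros $t$,
\[
H_f(iy)=\mathrm{const}+\sum_t\Bigl(\frac t{t^2+y^2}-\frac t{t^2+1}\Bigr)+i\sum_t\frac y{t^2+y^2}.
\]
If the zeros were bounded on one side, boundedness of the real part would give $\sum|t|/(t^2+1)<\infty$. The imaginary part would then tend to $0$.

The next lemma is related to MacLane's description of entire functions with real critical points \cite{Mac}. We give a direct proof.

\begin{lemma}\label{lemLP}
Let $f\in\LP$ have zeros unbounded in both directions, and let $F$ be a real primitive of $f$. Suppose that at each zero $x$ of $f$, either $F(x)=0$ or $F(x)f'(x)<0$. Then $F\in\LP$, and its zeros are unbounded in both directions.
\end{lemma}

\begin{proof}
Every real critical point at which $F\ne0$ is a strict local maximum of $|F|$. So $F$ vanishes somewhere in each closed interval between two zeros of $f$.

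The function $\Phi=F/f$ has only real simple poles with negative residues. Hence $\liminf\Im\Phi\ge0$ at every real point. By monotonicity,
\[
|F(x+iy)|\le|F(x)|+y|f(x+iy)| .
\]
Consider a vertical half-strip whose base joins two real zeros of $F$. The harmonic function $\Im\Phi+y$ is bounded below in it and nonnegative on its sides. By the Phragm\'en--Lindel\"of principle, $\Im\Phi+y\ge0$ in the half-strip, and hence on $\C_+$.

Since $f$ has infinitely many zeros, $y\Im H_f(iy)\to\infty$. So $f(i\theta y)/f(iy)\to0$ for each $\theta\in(0,1)$, and integration gives $\Phi(iy)=o(y)$. A nonnegative harmonic function $v$ on $\C_+$ obeys $v(z)\ge\Im z\cdot\lim_{y\to\infty}v(iy)/y$. Applied to $v=\Im\Phi+y$, this gives $\Im\Phi\ge0$. As $\Phi$ is not constant, it has no zeros in $\C_+$, and $H_F=-1/\Phi$ maps $\C_+$ to itself.
\end{proof}

\begin{theorem}\label{thmCosine}
Let $F_0,F_1,\dots\in\LP$ obey $F_{k+1}'=F_k$, and let $F_0$ be balanced. Then $F_0(x)=\Re(Be^{-\zeta x})$ on $\R$, for some $B\ne0$ and $\zeta\in\C_+$. In particular, $H_{F_0}(iy)\to\zeta$ as $y\to\infty$.
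\end{theorem}

\begin{proof}
Write $H_k=H_{F_k}$, and let $\cC\subset\C_+$ be a compact set containing $H_0(iy)$ for large $y$. From $F_{k-1}=-H_kF_k$ and the Schwarz--Pick lemma,
\begin{equation}\label{step}
H_k-H_{k-1}=H_k'/H_k,\qquad|H_k(z)-H_{k-1}(z)|\le1/\Im z .
\end{equation}
Thus any sequence $R\to\infty$ has a subsequence along which $H_{\lfloor tR\rfloor}(Rw)\to h(t,w)$ locally uniformly on $[0,\infty)\times\C_+$. For all $y>0$ we have $h(0,iy)\in\cC$ and $|h(t,iy)-h(0,iy)|\le t/y$. Therefore $\Im h>0$.

Summing \eqref{step} and passing to the limit gives $\partial_th=\partial_wh/h$. Along characteristics,
\begin{equation}\label{char}
h\bigl(t,w-t/h(0,w)\bigr)=h(0,w).
\end{equation}
The limit points of $h(0,iy)$ as $y\downarrow0$ form a connected subset of $\cC$. By \eqref{char}, each of them solves $h(1,-1/\zeta)=\zeta$. If there were more than one, we would have $h(1,w)\equiv-1/w$, which is false for $w=iy$ with $y$ large. So $h(0,iy)\to\zeta\in\cC$. By Montel's theorem, $h(0,\e w)\to\zeta$ locally uniformly as $\e\downarrow0$.

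A diagonal argument now gives a new sequence $R\to\infty$, which we may take to be integers, for which $h(0,\cdot)\equiv\zeta$. By \eqref{char}, $h\equiv\zeta$ for this sequence. Thus $H_k(kw)\to\zeta$ locally uniformly on $\C_+$ along a sequence $k\to\infty$.

Along this sequence we apply Laplace's method to Cauchy's formula,
\[
F_0^{(j)}(0)=F_k^{(k+j)}(0)=\frac{(k+j)!}{\pi k^{k+j}}\,\Re\int_0^\pi e^{k\Psi_k(w)}w^{-j}\,d\theta,\qquad w=r_ke^{i\theta},
\]
where $\Psi_k(w)=k^{-1}\log F_k(kw)-\log w$. Since $\Psi_k'\to-\zeta-1/w$, the function $\Psi_k$ has a critical point $w_k\to-1/\zeta$, and we take $r_k=|w_k|$. Then
\[
\Psi_k(w_ke^{i\varphi})-\Psi_k(w_k)\to e^{i\varphi}-1-i\varphi
\]
with all derivatives, uniformly on compact subarcs of the open semicircle. The real part of the limit has a unique, nondegenerate maximum at $\varphi=0$. The arcs where $\Im w<\delta$ are exponentially negligible for small $\delta$, because $|F_k(kw)|\le|F_k(k\Re w+ik\delta)|$ there. Using $(k+j)!/(k!\,k^j)\to1$, we obtain for each fixed $j$
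\[
F_0^{(j)}(0)=\Re\bigl[B_k\bigl((-\zeta)^j+o(1)\bigr)\bigr],
\]
with $B_k\in\C$ independent of $j$. Since $\zeta\notin\R$, the cases $j=0,1$ show that $B_k$ is bounded. Any limit point $B$ has the required property.
\end{proof}

\section{Universality from bounds on the Stieltjes transform}\label{secPoly}

In this section we prove Theorem~\ref{thmPoly}. We first relate $m_n$ to the zeros of the kernel.

\begin{lemma}\label{lemBloch}
Let $y$ be interior to $J_n$, and let $q=\cK_n(\cdot,y)$. Then $q$ has only real zeros, and with an absolute constant $C$,
\[
|m_n(w)+q'(w)/q(w)|\le C/\Im w,\qquad w\in\C_+ .
\]
\end{lemma}

\begin{proof}
Fix $w$ and put
\[
P(z)=1-(z-w)\int\frac{\cK_n(z,t)}{t-w}\,d\mu(t).
\]
Then $\deg P\le n$, $P(w)=1$, and $P(x)(x-w)^{-1}\mu\perp\cG_n$. Moreover, $P'(w)=-m_n(w)$. Indeed,
\[
P'(w)+m_n(w)=\int\frac{\cK_n(t,t)-\cK_n(w,t)}{t-w}\,d\mu(t)
\]
is the trace of the nilpotent map $p\mapsto(p(t)-p(w))/(t-w)$ on polynomials of degree less than $n$.

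For $\alpha\in\{1,i\}$, let $Q$ be the real polynomial equal to $2\Re[\alpha P(x)(x-\bar w)]$ on $\R$. Then $Q(w)=\alpha(w-\bar w)\ne0$ and
\[
\frac{Q'(w)}{Q(w)}=-m_n(w)+\frac{1+(\bar\alpha/\alpha)\overline{P(\bar w)}}{w-\bar w}.
\]
The term containing $\alpha$ cancels when we average over the two values. So it suffices to bound $q'/q-Q'/Q$ at $w$ by $C/\Im w$.

Since $Q|x-w|^{-2}\mu\perp\cG_n$ and $\deg Q\le n+1$, all zeros of $Q$ are real by \eqref{basic}. For real $t$, the measure $(q-tQ|x-w|^{-2})\mu-\delta_y$ also annihilates $\cG_n$. Hence
\[
q(z)(z-w)(z-\bar w)-tQ(z)
\]
is a nonzero real polynomial of degree at most $n+1$ with at least $n-2$ real zeros. It has at most one zero in $\C_+$. For $t=0$ this zero is $w$, so $q$ has only real zeros. In general, we see that $G(z)=q(z)(z-w)(z-\bar w)/Q(z)$ takes each real value at most once in $\C_+$.

Let $|z-w|=\frac12\Im w$. On the disk of radius $\frac12\Im w$ about $z$, $\log G$ is analytic. Its image contains no disk of radius greater than $2\pi$, since otherwise $G$ would take a positive value twice. Bloch's theorem gives $|G'(z)/G(z)|\le C/\Im w$. Thus $|q'/q-Q'/Q|\le C/\Im w$ on this circle, and by the maximum principle also at $w$.
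\end{proof}

Now assume Theorem~\ref{thmPoly}(i), and pass to a subsequence along which $m_n\to m$ locally uniformly on $\C_+$. Let $y_n\to y\in\R$.

\begin{lemma}\label{lemShape}
The limit $\lim_{t\to\infty}m(it)=-c+i\pi\rho$ exists and lies in $\C_+$. Along a further subsequence, there are $A_n>0$ such that, locally uniformly on $\C$,
\[
A_n^{-1}e^{az}\cK_n(z,y_n)\to\kappa(z-y),\qquad\kappa(z)=e^{(a+c)z}\frac{\sin\pi\rho z}{\pi z}.
\]
\end{lemma}

\begin{proof}
Let $f_n$ be the positive multiple of $e^{az}(z-y_n)\cK_n(z,y_n)$ with $|f_n(i)|=1$. By Lemma~\ref{lemBloch}, $f_n\in\LP$ and $|H_{f_n}-m_n+a|\le C/\Im z$. So the $f_n$ are locally bounded on $\C_+$ and, by vertical monotonicity, on $\C$. A subsequence converges to some $F_0\in\LP$ with
\begin{equation}\label{Hm}
|H_{F_0}(z)-m(z)+a|\le C/\Im z .
\end{equation}
By (i), $F_0$ is balanced.

Consider the functions
\[
h_j(x)=\frac{g_{n,j+1}(x)-g_{n,j+1}(y_n)}{x-y_n},\qquad0\le j\le n-2 .
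\]
A nonzero combination of the first $k$ of them has at most $k-1$ zeros. Each $h_j$ tends in $C^\infty_{\mathrm{loc}}$ to a polynomial of degree $j$, and $h_0\to1$. So the system $h_j/h_0$ obeys (R1), with $n-1$ in place of $n$, after a triangular change of basis.

The measure $h_0f_ne^{-ax}\mu_n$ annihilates this system and tends vaguely to $F_0\,dx$. It has at least $n-1$ sign changes, while $f_n$ has at most $n$ zeros. Hence all zeros of $f_n$ are simple, and Lemma~\ref{lemRolle} applies to the primitives $U_{n,k}$ of this measure. Since $F_0$ has infinitely many zeros, each $U_{n,k}$ has a zero in a bounded interval independent of $n$. After a diagonal extraction, $U_{n,k}\to F_k$ locally uniformly on $\R$, where $F_{k+1}'=F_k$.

We claim that for each $k$ and $x_0\in\R$, the number of sign changes of $U_{n,k}$ in a small interval $(x_1,x_2)$ about $x_0$ is, for large $n$, the order of vanishing of $F_k$ at $x_0$. For $k=0$ this is Hurwitz's theorem. Assume it for $k$.

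If $F_{k+1}(x_0)=0$, then $e_k(x_1)=1$ and $e_k(x_2)=0$ for large $n$. By \eqref{Rolle} the number of sign changes increases by one, as does the order of vanishing.

If $F_{k+1}(x_0)\ne0$, the claim for $k+1$ is trivial. In this case \eqref{Rolle} says that the order of $F_k$ at $x_0$ equals $e_k(x_2)-e_k(x_1)$. So if $F_k(x_0)=0$, the zero is simple and $F_{k+1}(x_0)F_k'(x_0)<0$.

This proves the claim and verifies the hypothesis of Lemma~\ref{lemLP} at every step. Thus all $F_k$ lie in $\LP$. Theorem~\ref{thmCosine} and \eqref{Hm} show that $m(it)$ has a limit $-c+i\pi\rho\in\C_+$. Since $F_0(y)=0$, they also give $F_0(z)=B(z-y)\kappa(z-y)$. Finally, $B>0$ because $\cK_n(y_n,y_n)\ge0$.
\end{proof}

It remains to identify the amplitude.

\begin{lemma}\label{lemAmplitude}
In Lemma~\ref{lemShape}, $A_n\to1$.
\end{lemma}

\begin{proof}
The measures $\nu_n=(\cK_n(\cdot,y_n)\mu_n-\delta_{y_n})/(1+A_n)$ satisfy the hypotheses of Lemma~\ref{lemRolle}. We use the coordinate $x-y_n$. Along a subsequence,
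\[
\nu_n\to\alpha\kappa\,dx-\beta\delta_0,\qquad\alpha,\beta\ge0,\quad\alpha+\beta=1,
\]
and we must show that $\alpha=\beta$.

Away from $0$, the sign changes of $\nu_n$ converge to the points of $\rho^{-1}\mathbb Z$, one to each. By Lemma~\ref{lemRolle}, the primitives of $\nu_n$ converge along a subsequence to functions $U_k$, with $U_1'=\alpha\kappa-\beta\delta_0$ and $U_{k+1}'=U_k$. Each $U_k$ has zeros unbounded in both directions.

Put $c'=a+c$. By reflection we may assume $c'\ge0$. If $\alpha=0$, then $U_1$ is constant on both half-lines, hence zero, which is impossible. If $c'=0$, then $U_1$ has limits at $\pm\infty$. They must vanish, so $\alpha=\beta$. It remains to exclude the case $c'>0$, $\alpha>0$, $\alpha\ne\beta$.

By induction on $k$, each $U_k$ has a limit at $-\infty$, this limit is zero, and $U_k$ decays exponentially there. Let $s=c'+i\pi\rho$, so that $\kappa(x)=\frac1{2\pi i}\int_{\bar s}^se^{ux}du$. Integrate $j$ times from $-\infty$ and move the contour to the left of $0$. For $x>0$ this gives
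\[
U_j(x)=\frac\alpha\pi\Im\int_{-|s|}^su^{-j}e^{ux}\,du+(\alpha-\beta)\frac{x^{j-1}}{(j-1)!},
\]
where the integral is along the circle $|u|=|s|$ in $\C_+$. Integration by parts shows that, as $x\to\infty$, the integral equals
\begin{equation}\label{endpoint}
\frac{s^{-j}e^{sx}}{x-j/s}\,(1+o(1))\qquad\text{uniformly for }1\le j\le|s|x .
\end{equation}
By Stirling's formula, the ratio of $x^{j-1}/(j-1)!$ to the modulus of \eqref{endpoint} is $e^{x\psi(j/x)+o(x)}$, where $\psi(t)=t\log(e|s|/t)-c'$. The function $\psi$ increases on $(0,|s|)$, and $\psi(0+)<0<\psi(c')$. Let $t_0\in(0,c')$ be its zero.

Fix a small $\e>0$ and let $x$ be large. For $(t_0+\e)x\le j\le|s|x$, $U_j(x)$ has the sign of $\alpha-\beta$. For $j\le(t_0-\e)x$, it is the imaginary part of a number whose argument decreases by $\vartheta+o(1)$ at each step in $j$, where $\vartheta=\arg s$. Consequently, for $c'x\le k\le|s|x$,
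\[
\sum_{j<k}e_j(x)=\frac{\vartheta t_0}\pi\,x+o(x).
\]

For large $k$, take generic $x_1,x_2\in[k/|s|,k/c']$ within distance $1$ of the respective endpoints. Then $U_k$ has no zero in $[x_1,x_2]$. Sum \eqref{Rolle} over the first $k$ levels and let $n\to\infty$ to get
\[
\rho(x_2-x_1)=\frac{\vartheta t_0}\pi(x_2-x_1)+o(k).
\]
So $\pi\rho=\vartheta t_0$. But $\vartheta t_0<c'\tan\vartheta=\pi\rho$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmPoly}]
Assume (i), and take any subsequence along which $m_n$ converges. The numbers $c,\rho$ in Lemma~\ref{lemShape} do not depend on $y_n$. So Lemmas~\ref{lemShape} and~\ref{lemAmplitude} give, along this subsequence,
\[
e^{ay}\cK_n(z,y)\to e^{c(z-y)}\frac{\sin\pi\rho(z-y)}{\pi(z-y)}
\]
locally uniformly on $\C\times\R$, with $-c+i\pi\rho\in\cC$. This implies (ii).

Conversely, (ii) shows that for $q=\cK_n(\cdot,0)$,
\[
-q'(it)/q(it)=-c_n+i\pi\rho_n\coth(\pi\rho_nt)-i/t+o(1).
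\]
The right side is within $1/t+o(1)$ of $\zeta_n$. Lemma~\ref{lemBloch} now gives the last assertion of the theorem, and with it (i).
\end{proof}

\section{Universality in measure}\label{secMeasure}

By the theorems of Egorov and Lusin, we may discard a set of small measure and assume that $E$ is compact, that $f_\mu$ is continuous on $E$, and that \eqref{density} holds uniformly on $E$. Given $\xi_n\in E$ and $T_n\to\infty$, consider
\[
\mu_n(A)=\frac{T_n}{f_\mu(\xi_n)}\,\mu(\xi_n+A/T_n),\qquad g_{n,j}(x)=g_j(\xi_n+x/T_n).
\]
Then $\mu_n\to dx$ vaguely. The corresponding kernel is $f_\mu(\xi_n)T_n^{-1}K_n(\xi_n+x/T_n,\xi_n+y/T_n)$, and likewise for $\cK_n$.

For a fixed system with regular points, Hypothesis~\ref{hypFlat} holds with $a=0$. Indeed, by the Wronskian condition, $\cG_{j+1}/g_0$ contains a function equal to $(t-\xi_n)^j/j!+O(|t-\xi_n|^{j+1})$, with bounded coefficients. After multiplication by $T_n^j$ it obeys \eqref{flat}.

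\begin{proof}[Proof of Theorem~\ref{thmPoint}]
Sufficiency is Theorem~\ref{thmSym} with $\xi_n=\xi$ and $T_n=\tau_n$. Conversely, \eqref{bulk} implies that the rescaled $\Lambda_n$ tends vaguely to $dx$, so \eqref{novoid1} holds with $\gamma=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMeasure}]
We may also assume that $\tau_n\to\infty$ uniformly on $E$. Suppose that, along a subsequence, the supremum exceeds $\e$ on sets $E_n\subset E$ with $|E_n|\ge2\e$.

Let $\lambda_n(\xi)$ be the power of two with $1\le\lambda_n(\xi)\tau_n(\xi)<2$. For each $n$ it takes finitely many values on $E$. Given $R$ and $\gamma$, put $Q(\xi)=[\xi,\xi+R\lambda_n(\xi))$. Let $B^+_{n,R}$ be the set of $\xi\in E$ with
\[
\bigl|\{x\in E\cap Q(\xi):\lambda_n(x)\le\lambda_n(\xi)\}\bigr|<2\gamma|Q(\xi)| .
\]
We claim that $|B^+_{n,R}|\le4\gamma(\diam E+1)$ for large $n$.

It suffices to estimate a compact subset on which $\lambda_n$ is continuous. In this subset choose $\xi_1,\xi_2,\dots$ successively: among the points not covered by the earlier intervals $Q(\xi_i)$, take the leftmost of those with the largest $\lambda_n$. A later interval either lies to the right of $Q(\xi_i)$, or starts to its left and has at most half its length. So the right halves of the chosen intervals are disjoint. The process therefore stops, and $\sum|Q(\xi_i)|\le2(\diam E+1)$ for large $n$. Every point $x$ of the subset lies in some $Q(\xi_i)$ with $\lambda_n(x)\le\lambda_n(\xi_i)$. This proves the claim.

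Define $B^-_{n,R}$ by reflection, let $B_{n,R}$ be the union of the two sets, and fix $\gamma$ so that $|B_{n,R}|\le\e$ for each $R$ and large $n$. Since $d\Lambda_n\ge\tau_n\,dx$ on $E$, every $\xi\in E\setminus B_{n,R}$ obeys
\begin{equation}\label{good}
\min_\pm\Lambda_n\bigl(\xi\pm\tau_n(\xi)^{-1}[\gamma R,2R]\bigr)\ge\gamma R .
\end{equation}

Map each $\xi\in E_n$ to the sequence $(1_{\xi\notin B_{n,R}})_{R\in\mathbb N}\in\{0,1\}^{\mathbb N}$, and take a weak limit point of the images of Lebesgue measure. In the limit, each coordinate equals $1$ on a set of measure at least $\e$. So the support of the limit contains a sequence with infinitely many ones. Hence, along a subsequence, we can choose $\xi_n\in E_n$ such that, for infinitely many $R$, \eqref{good} holds at $\xi_n$ for all large $n$. Theorem~\ref{thmSym} with $T_n=\tau_n(\xi_n)$ now contradicts $\xi_n\in E_n$.
\end{proof}

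\begin{proof}[Proof of Theorem~\ref{thmModels}]
We take $T_n=n$. We first check that, after discarding a further set of small measure, \eqref{flat} holds along a subsequence whenever $\xi_n\to\xi$ in $E$. By Egorov's theorem we may assume that $n(V(\xi_n+x/n)-V(\xi_n))\to V'(\xi)x$ locally uniformly. Thus the factor $e^{-nV}$ only affects $a$, and cases (a) and (c) follow from the discussion above.

In case (b), list first $w_l,xw_l,\dots,x^{n_l-1}w_l$ for an index $l$ with $n_l\ge n/d$. Then enlarge the multi-index one step at a time. This is a Markov system with $g_j/g_0=x^j$ for $j<n/d$.

In case (d), any ordering of the exponents gives a Markov system. Some interval of length $O(n^{-1/2})$ contains at least $\sqrt n$ of them, and we list these first. Pass to a subsequence along which $a_{n,0}$ converges. The divided differences of $u\mapsto e^{(u-a_{n,0})x}$ at the first $j+1$ exponents tend to $x^j/j!$.

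In case (e), the Markov property follows from the composition formula. Outside a countable set of $\xi$, the function $\xi t-W(t)$ has a unique maximizer $t_*$. Let $P_j$ be the monic orthogonal polynomials of $d\pi_n=e^{n(\xi_nt-W(t))}dt$. By Andr\'eief's identity,
\[
\int P_j(t)e^{xt}\,d\pi_n(t)\Big/\int P_j^2\,d\pi_n
\]
is the mean of the divided difference of $t\mapsto e^{xt}$ at points $t_0,\dots,t_j$ whose law is proportional to $\prod_{i<l}(t_i-t_l)^2\prod d\pi_n(t_i)$. By Laplace's method these points concentrate at $t_*$, with all exponential moments. So the quotient tends to $e^{t_*x}x^j/j!$ locally uniformly on $\C$, which gives \eqref{flat}.

Next we check Theorem~\ref{thmPoly}(i). The measure $\Lambda_n$ has mass $n$. By the weak type bounds for the Hardy--Littlewood maximal function and the maximal Hilbert transform \cite{Stein}, outside a set of $\xi$ of measure at most $C/M$,
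\begin{equation}\label{upper}
\sup_{t>0}\left|\int\frac{d\Lambda_n(x)}{x-\xi-it}\right|\le Mn .
\end{equation}
Consider also the set of $\xi\in E$ such that $\Lambda_n((\xi-t,\xi+t))<nt/M$ for some $t\le1$. Any compact subset is covered by such intervals with overlap at most two. So the set has $\Lambda_n$-measure at most $n(\diam E+2)/M$. Its part on which $\tau_n\ge\delta n$ has Lebesgue measure at most $(\diam E+2)/(M\delta)$. Off this set,
\begin{equation}\label{lower}
\Im\int\frac{d\Lambda_n(x)}{x-\xi-it}\ge\frac n{2M},\qquad0<t\le1 .
\end{equation}

If the theorem failed, then for large $M$ we could find, along a subsequence, points $\xi_n\in E$ obeying \eqref{badset}, \eqref{upper} and \eqref{lower}. After rescaling, the last two conditions give Theorem~\ref{thmPoly}(i). Then (ii) holds with $\rho_n=\tau_n(\xi_n)/n+o(1)$, which contradicts \eqref{badset}.
\end{proof}

Finally, we show that Theorem~\ref{thmMeasure} has no pointwise version without a condition such as \eqref{novoid1}.

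\begin{example}\label{exAiry}
Let $\mu$ be Lebesgue measure on $(0,\infty)$. Let the system consist of the successive blocks $x^le^{-\lambda_ix}$, $0\le l<i\lambda_i$, where $\lambda_1<\lambda_2<\cdots$ are positive integers. If the $\lambda_i$ grow fast enough, then every $\xi>0$ is regular and $K_n(\xi,\xi)\to\infty$, but \eqref{bulk} fails at every $\xi>0$.
\end{example}

\begin{proof}
These exponential polynomials form a Markov system with nonvanishing Wronskians. Orthonormalizing the $i$-th block alone gives the Laguerre functions $\phi_l(x)=\sqrt{2\lambda_i}\,L^{(0)}_l(2\lambda_ix)e^{-\lambda_ix}$. By the Takenaka--Malmquist formula, orthonormalizing it after the earlier blocks multiplies the Laplace transforms of the $\phi_l$ by a finite Blaschke product determined by those blocks. This replaces $\phi_l$ by $\phi_l+b*\phi_l$, where $b\in L^2(0,\infty)$ does not depend on $\lambda_i$. By Bessel's inequality, $\sum_l|b*\phi_l(x)|^2\le\|b\|_2^2$.

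For $\xi\in[1/i,i]$, stop after $N=\lfloor\lambda_i\xi/2\rfloor$ functions of the $i$-th block. The soft edge $2N/\lambda_i$ of the Laguerre kernel $\sum_{l<N}\phi_l(x)\phi_l(y)$ is then within $O(1/N)$ of $\xi$. On the scale $N^{-2/3}$ about $\xi$, this kernel has size $N^{2/3}$ and has the Airy kernel as its limit when $\lambda_i\to\infty$ \cite{For}. By the Cauchy--Schwarz inequality, $K_n$ differs from it there by $O(N^{1/3})$, with a constant depending only on $i$ and the earlier blocks. So if the $\lambda_i$ grow fast enough, the quotient in \eqref{bulk} converges at every $\xi$, along a subsequence, to a rescaled Airy kernel.
\end{proof}

\end{document}
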